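\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\la}{\lambda}
\newcommand{\Xan}{X^{\mathrm{an}}}
\newcommand{\Xdiv}{X^{\mathrm{div}}}
\newcommand{\Mdiv}{\mathcal{M}^{\mathrm{div}}}
\newcommand{\triv}{\mathrm{triv}}
\newcommand{\Bp}{\mathbf{B}_+}
\DeclareMathOperator{\en}{E}
\DeclareMathOperator{\ess}{S}
\DeclareMathOperator{\tee}{T}
\DeclareMathOperator{\dd}{d}
\DeclareMathOperator{\CPSH}{CPSH}
\DeclareMathOperator{\Ent}{Ent}
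\DeclareMathOperator{\FS}{FS}
\DeclareMathOperator{\IN}{IN}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{exam}[prop]{Example}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{corD}{Corollary D}

\title[A quantitative valuative criterion for K-stability]
{A quantitative valuative criterion for K-stability\\ with arbitrary polarization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Divisorial stability of a polarized pair is defined by testing convex
combinations of arbitrarily many divisorial valuations. We show that averages
of $N$ valuations compute a stability threshold up to an error
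$C_n\kappa N^{-1/2n}$. Here $C_n$ depends only on the dimension $n$, and
$\kappa$ is a numerical invariant that vanishes in the log Fano case. This
extends the Fujita--Li criterion to a necessary and sufficient criterion for
the existence of a unique cscK metric. The main step is a sampling inequality,
with optimal exponent, for the energy of measures on the Berkovich space. We
also prove the conjecture of Boucksom and Jonsson on the entropy of the
canonical approximants of a divisorial norm, with a rate of convergence.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The K-stability of a log Fano pair can be checked one divisorial valuation at a
time~\cite{Fuj19,Li17}, and much of the algebraic theory rests on this fact.
Dervan and Legendre~\cite{DL23} defined the corresponding invariant for an
arbitrary polarization. Boucksom and Jonsson~\cite{BoJ25a,BoJ23} extended it to
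convex combinations of divisorial valuations, and so obtained the notion of
\emph{divisorial stability}. For polarized manifolds, this condition is now
known to characterize the existence of a unique constant scalar curvature
K\"ahler (cscK) metric~\cite{Li22,BoJ25b}; see also~\cite{DZ25,Tru26}.

Unlike the Fujita--Li criterion, divisorial stability involves an unbounded
number of valuations. The introduction of~\cite{BoJ23} asks whether this number
can be bounded. It also conjectures that the invariant of a divisorial norm is
the limit of the invariants of its canonical approximants. We answer the
question up to an explicit error term, and we prove the conjecture.

Throughout, $(X,B;L)$ is a \emph{polarized pair} over an algebraically closed
field $k$ of characteristic $0$. Thus $X$ is a normal projective variety of
dimension $n\ge1$, $B$ is a $\Q$-Weil divisor such that $K:=K_X+B$ is
$\Q$-Cartier, and $L$ is an ample $\Q$-line bundle.

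\subsection*{Testing stability with $N$ valuations}
A \emph{divisorial measure} is a probability measure $\mu$ with finite support
in the set $\Xdiv$ of divisorial valuations. It has an energy
$\|\mu\|=\|\mu\|_L$ and an entropy $\Ent(\mu)=\int A_{X,B}\,d\mu$, where
$A_{X,B}$ is the log discrepancy. The invariant of~\cite{BoJ23} is
\[
\beta(\mu):=\Ent(\mu)+\frac{d}{ds}\bigg|_{s=0}\|\mu\|_{L+sK},
\]
and the pair is divisorially stable if $\beta\ge\e\|\cdot\|$ for some $\e>0$.

The energy of a Dirac mass $\delta_v$ is the expected vanishing order
$\ess(v)$. We set $\ess(\mu):=\int\ess(v)\,d\mu$, and introduce the thresholds
\[
\tau:=\inf_\mu\frac{\beta(\mu)}{\ess(\mu)},\qquad
\tau_N:=\inf_{v_1,\dots,v_N}
\frac{\beta\left(\frac1N\sum_i\delta_{v_i}\right)}{\frac1N\sum_i\ess(v_i)}.
\]
The infima run over divisorial measures and over $N$-tuples in $\Xdiv$,
respectively, for which the denominator is nonzero. The inequality $\tau_1>0$
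is the uniform valuative stability of~\cite{DL23}. For a subklt pair, $\tau>0$
is equivalent to divisorial stability. Finally, set
\[
\kappa:=\inf\left\{t>0\mid K+\la L\text{ and }tL-(K+\la L)
\text{ are nef for some }\la\ge0\right\}.
\]
This vanishes when $K\equiv-\la L$ with $\la\ge0$.

\begin{thmA}
There is a constant $C_n>0$, depending only on $n$, such that every polarized
pair of dimension $n$ satisfies
\[
\tau\le\tau_N\le\tau+C_n\,\kappa\,N^{-1/2n}\qquad\text{for all }N\ge1.
\]
\end{thmA}

The error term involves neither the degree of $L$, nor the singularities of the
pair, nor the complexity of the valuations. For a log Fano pair we recover
$\tau=\tau_1$.

The valuations are found by sampling. For a divisorial measure $\mu$, let
$v_1,\dots,v_N$ be independent random valuations with law $\mu$, and let
$\mu_N:=\frac1N\sum_i\delta_{v_i}$. The expectation of $\Ent(\mu_N)$ is
$\Ent(\mu)$. For the energy we prove:

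\begin{thmB}
For any divisorial measure $\mu$ and any $N\ge1$, we have
\[
\|\mu\|\le\EE\|\mu_N\|\le\|\mu\|+C_nN^{-1/n}\ess(\mu).
\]
The exponent $1/n$ is optimal.
\end{thmB}

To deduce Theorem~A we differentiate with respect to the polarization, which
requires a second order estimate for $L\mapsto\|\mu\|_L$. That estimate and
Theorem~B both come from Proposition~\ref{prop:stab}, a quantitative form of
the correspondence between divisorial norms and divisorial measures
in~\cite[Theorem~C]{BoJ25a}.

\subsection*{Canonical approximants}
A rational divisorial norm $\chi$ on the section ring of $L$ need not be of
finite type. Its restriction to $H^0(X,dL)$ generates a norm $\chi_d$ of finite
type, which up to scaling is an ample test configuration. The conjecture
of~\cite{BoJ23} predicts that $\Ent(\MA(\chi_d))\to\Ent(\MA(\chi))$.

\begin{thmC}
Let $\chi$ be a rational divisorial norm. For $d$ sufficiently divisible,
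\[
\dd_1(\chi_d,\chi)=O(d^{-2}),\qquad
\int\left(1+|A_{X,B}|\right)d\,|\MA(\chi_d)-\MA(\chi)|=O(d^{-1}).
\]
In particular, $\Ent(\MA(\chi_d))=\Ent(\MA(\chi))+O(d^{-1})$.
\end{thmC}

The implicit constants here depend on $\chi$ and on the pair. Theorem~C follows
from a statement on arbitrary big line bundles: Fujita approximation by base
ideals converges at the rate $d^{-2}$ (Theorem~\ref{thm:fujita}).

\begin{corD}
Let $C_n$ be as in Theorem~A.
\begin{itemize}
\item[(i)] A polarized subklt pair is uniformly K-stable iff
$\tau_N>C_n\kappa N^{-1/2n}$ for some $N$.
\item[(ii)] If $k=\C$, $X$ is smooth and $B=0$, this holds iff $c_1(L)$
contains a unique cscK metric.
\item[(iii)] Suppose $\tau<-\e<0$, and let $N\ge(C_n\kappa/\e)^{2n}$ be a
positive integer. Then there is a rational divisorial norm $\chi$, defined by
at most $N$ valuations, such that $\chi_d$ is a destabilizing test
configuration for all sufficiently divisible $d$.
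\end{itemize}
\end{corD}

\subsection*{Relation to earlier work}
Trusiani~\cite{Tru26} proved the entropy regularization conjecture for
polarized manifolds, that is, the existence of an approximating sequence of
test configurations with converging entropy. He used special Fujita
approximations, as proposed by Li~\cite{Li23}; see also~\cite{DZ26}, and
\cite{FHX26} for singular varieties. We therefore claim no novelty for the
equivalence between divisorial stability, uniform K-stability and the existence
of a cscK metric. The point of Theorem~C is that it concerns the canonical
approximants and gives rates, for an arbitrary pair. Its proof uses the
orthogonality estimate of~\cite{BDPP13} and the fact, found in~\cite{ELSV04},
that derivatives lie in multiplier ideals.

The barrier in Proposition~\ref{prop:stab} is modelled on the stability
estimates for complex Monge--Amp\`ere equations in~\cite{Kol03,GLZ18}.
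Sparsifying a convex combination by sampling is Maurey's empirical method, and
controlling the bias by replacing one sample is a standard device in
statistical learning~\cite{BE02}.

Theorem~A is not an exact bound on the number of valuations: when $\kappa>0$,
the number it requires grows as $\tau$ approaches $0$. We do not know whether
the exponent $1/2n$ is optimal, and we do not apply the criterion to new
explicit examples.

\subsection*{Organization}
The results we use are collected in~\S\ref{sec:back}. In~\S\ref{sec:MA} we
prove the stability estimate and study the dependence of the energy on $L$.
Theorems~A and~B are proved in~\S\ref{sec:sampling}, and Theorem~C and
Corollary~D in~\S\ref{sec:approx}.

\subsection*{Notation and conventions}
\begin{itemize}
\item We write $x\lesssim y$ if $x\le Cy$ for a constant $C>0$ depending only
on $n$.
\item We set $V=V_L:=(L^n)$ and $R_m:=H^0(X,mL)$. A subscript indicates the
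polarization when several are in use.
\item The trivial valuation $v_\triv$ counts as divisorial. The set of
divisorial measures is $\Mdiv$, and $\mu_v:=\mu(\{v\})$.
\end{itemize}

\section{Background}\label{sec:back}

\subsection{Divisorial norms and measures}
We follow the terminology of~\cite{BoJ25a} for norms on the section ring, their
volume, the pseudo-metric $\dd_1$, and the operators $\FS$, $\IN$ and $\MA$.
The energy $\|\mu\|$ is denoted there by $\en^\vee(\mu)$. A finite set
$\Sigma\subset\Xdiv$ and a vector $c\in\R^\Sigma$ define a \emph{divisorial
norm}
\[
\chi_c(s):=\min_{v\in\Sigma}\{v(s)+mc_v\},\qquad s\in R_m,
\]
which is \emph{rational} if $c$ can be taken in $\Q^\Sigma$. We have
$\FS(\chi_c)\le c$ on $\Sigma$. The following facts are from~\cite{BoJ25a}.
\begin{itemize}
\item[(N1)] We have
$\|\mu\|=\sup_\chi\{\vol(\chi)-\int\FS(\chi)\,d\mu\}$, and a norm $\chi$
achieves the supremum iff $\MA(\chi)=\mu$ (Proposition~7.8).
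\item[(N2)] The measure $\MA(\chi_c)$ is supported in $\Sigma$. Each
$\mu\in\Mdiv$ equals $\MA(\chi)$ for a divisorial norm $\chi$, unique up to
translation. For any finite $\Sigma\supset\supp\mu$, this norm is $\chi_c$ with
$c=\FS(\chi)|_\Sigma$ (Corollary~7.16 and Proposition~6.5).
\item[(N3)] If $\chi\le\chi'$, then $\dd_1(\chi,\chi')=\vol(\chi')-\vol(\chi)$.
Taking the minimum with a fixed norm does not increase $\dd_1$ (Lemmas~3.1
and~3.2).
\item[(N4)] The maximal vanishing order $\tee(v)$ satisfies
$\|\delta_v\|=\ess(v)\le\tee(v)\le(n+1)\ess(v)$ (Theorem~7.22 and Lemma~3.14).
If $\f$ is $L$-psh or of the form $\FS(\chi)$, and $\f(v_\triv)=0$, then
$-\tee\le\f\le0$ (\S4.1).
\end{itemize}
The energy is convex, so $\|\mu\|\le\ess(\mu)$. We also set
$\tee(\mu):=\int\tee\,d\mu\lesssim\ess(\mu)$.

By~\cite[Theorem~A and \S2]{BoJ23}, $L\mapsto\|\mu\|_L$ extends to a $C^1$
function on the ample cone, homogeneous of degree $1$. Its directional
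derivative $\nabla_\theta\|\mu\|$ is continuous in $\mu$ for the strong
topology, and $|\nabla_\theta\|\mu\||\le C\|\mu\|$ with $C$ independent of
$\mu$. If $\chi$ is an ample test configuration, then $\beta(\MA(\chi))$ is its
non-Archimedean Mabuchi energy and $\|\MA(\chi)\|$ is its minimum norm. Uniform
K-stability thus means that $\beta\ge\e\|\cdot\|$ on such measures, for some
$\e>0$.

\subsection{Potentials}\label{sec:pot}
Assume here that $X$ is smooth, so that the envelope property
holds~\cite{BoJ22}. For $\mu\in\Mdiv$, let $\chi$ be as in (N2), normalized so
that the \emph{potential} $\f_\mu:=\FS(\chi)$ vanishes at $v_\triv$. It lies in
the space $\CPSH(L)$ of continuous $L$-psh functions, and $\MA(\f_\mu)=\mu$,
see~\cite[Corollary~6.14, Proposition~7.4]{BoJ25a}. For measures supported in a
fixed finite set, the values of $\f_\mu$ on $\Xdiv$ depend continuously on
$\mu$, see~\cite[\S4.3, Lemma~7.12]{BoJ25a}.

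If $\psi\in\CPSH(L)$ satisfies $\psi\le\f_\mu$ on $\supp\mu$, then
$\IN(\psi)\le\chi$ by (N2), and so $\psi=\FS(\IN(\psi))\le\f_\mu$. Hence
\begin{equation}\label{equ:dom}
\sup_{\Xan}(\psi-\f_\mu)=\max_{\supp\mu}(\psi-\f_\mu)
\quad\text{for all }\psi\in\CPSH(L).
\end{equation}
The Monge--Amp\`ere energy $\en$ is concave on $\CPSH(L)$, with
\begin{equation}\label{equ:conc}
\en(\psi)-\en(\f)\le\int(\psi-\f)\MA(\f).
\end{equation}
Since $\en(\f_\mu)-\int\f_\mu\,d\mu=\|\mu\|\ge0$, (N4) gives
\begin{equation}\label{equ:Ebound}
-\tee(\mu)\le\en(\f_\mu)\le0.
\end{equation}

We also use the energy pairing $(\theta_0,\f_0)\cdots(\theta_n,\f_n)$ and the
mixed measures $\bigwedge_{i=1}^n(\theta_i+dd^c\f_i)$ of~\cite{BoJ22}. They are
multilinear in the pairs $(\theta_i,\f_i)$, and
\[
\en(\f)=\frac{(L,\f)^{n+1}}{(n+1)V},\qquad\MA(\f)=V^{-1}(L+dd^c\f)^n.
\]
Suppose that each pair is of the form $(L,\f)$ with $\f\in\CPSH(L)$ and
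$\f\le0$, or of the form $(\theta,0)$ with $\theta$ nef. Then the pairing is
nonpositive and the measure is nonnegative. If $L'-L$ is nef, then
$\CPSH(L)\subset\CPSH(L')$ and $\tee_L\le\tee_{L'}$.

\subsection{Volumes of big classes}
Let $Y$ be a smooth projective variety of dimension $n+1$. We write $\Bp$ for
the augmented base locus.
\begin{itemize}
\item[(V1)] On the big cone, $\vol^{1/(n+1)}$ is concave, and $\vol$ is of class
$C^1$ with differential $(n+1)\langle\alpha^n\rangle$ at
$\alpha$~\cite[Theorem~A]{BFJ09}.
\item[(V2)] For a prime divisor $E$ and a big $\Q$-class $\alpha$, the number
$\langle\alpha^n\rangle\cdot E$ is positive iff $E\not\subset\Bp(\alpha)$, and
it is then the restricted volume~\cite{BFJ09}. Its $n$-th root is concave and
homogeneous on the open convex cone of classes with $E\not\subset\Bp$, which
contains the ample cone~\cite[Theorem~A]{ELMNP09}.
\item[(V3)] Suppose that $P$ is nef, $\omega$ is big and nef, $\omega-P$ is
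pseudoeffective, and $\omega\pm G$ are nef. Then
$\vol(P+tG)\ge(P^{n+1})+(n+1)t(P^n\cdot G)-Ct^2$ for $t\in[0,1]$, where $C$
depends only on $n$ and $(\omega^{n+1})$~\cite[Corollary~3.4]{BFJ09}.
\end{itemize}

\section{Divisorial Monge--Amp\`ere equations}\label{sec:MA}
In this section we estimate how the potential of a divisorial measure changes
when the measure or the polarization is perturbed.

\subsection{The mass map}\label{sec:mass}
Fix a resolution $\pi\colon X'\to X$, equal to the identity if $X$ is smooth.
Let $Y\to X'\times\P^1$ be a $\mathbb{G}_m$-equivariant projective birational
morphism that is an isomorphism over $\P^1\smallsetminus\{0\}$, with $Y$
smooth. The components of the central fiber determine a finite set
$\Sigma\subset\Xdiv$ containing $v_\triv$, and we write
$Y_0=\sum_{v\in\Sigma}b_vE_v$. Every finite subset of $\Xdiv$ is contained in
such a set $\Sigma$. For $c\in\R^\Sigma$, put
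\[
F_L(c):=\vol(\chi_c),\qquad m_L(c):=\MA(\chi_c),\qquad
\cL_c:=L_Y+\sum_vb_vc_vE_v,
\]
where $L_Y$ is the pullback of $L$. Let $U_L\subset\R^\Sigma$ be the closure of
the set of $c$ such that $m_L(c)$ has full support in $\Sigma$.

\begin{lem}\label{lem:mass}
The following properties hold.
\begin{itemize}
\item[(i)] The function $F_L$ is concave and of class $C^1$, with gradient
$m_L$. If $c>0$, then
\begin{equation}\label{equ:model}
F_L(c)=\frac{\vol(\cL_c)}{(n+1)V},\qquad
m_L(c)_v=V^{-1}b_v\,\langle\cL_c^n\rangle\cdot E_v.
\end{equation}
\item[(ii)] If $\supp\mu\subset\Sigma$, then
$\|\mu\|=\max_c\{F_L(c)-\int c\,d\mu\}$, and the maximum is achieved at some
$c$ with $-\tee\le c\le0$.
\item[(iii)] If $c-c'$ achieves its maximum at $v$, then
$m_L(c)_v\le m_L(c')_v$.
\item[(iv)] The set $U_L$ is convex, and each function
$c\mapsto m_L(c)_v^{1/n}$ is concave on it. If $X$ is smooth and
$\supp\mu\subset\Sigma$, then $\f_\mu|_\Sigma\in U_L$.
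\item[(v)] If $L'-L$ is nef, then $V_{L'}m_{L'}(c)\ge V_Lm_L(c)$. In
particular, $U_L\subset U_{L'}$.
\end{itemize}
\end{lem}
The second formula in~\eqref{equ:model} is due to Li~\cite{Li23}.

\begin{proof}
Let $z$ be the coordinate on $\P^1$. For $c>0$ rational and $m$ sufficiently
divisible,
\begin{equation}\label{equ:sections}
H^0(Y,m\cL_c)=\bigoplus_{\la\in\N}z^{-\la}\{s\in R_m\mid\chi_c(s)\ge\la\}.
\end{equation}
Counting dimensions gives the first formula in~\eqref{equ:model}, which extends
to real $c>0$ by continuity. We have $F_L(c+a)=F_L(c)+a$ for $a\in\R$. By (V1),
$F_L$ is thus of class $C^1$, and $(F_L+a)^{1/(n+1)}$ is concave on $\{c>-a\}$.
Letting $a\to\infty$ shows that $F_L$ is concave. Since $F_L$ is nondecreasing,
its gradient is a probability measure on $\Sigma$.

For $\mu$ supported in $\Sigma$ and any $c$, (N1) gives
\[
F_L(c)-\int c\,d\mu\le\vol(\chi_c)-\int\FS(\chi_c)\,d\mu\le\|\mu\|.
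\]
Equality holds for the vector $c$ in (N2), and (ii) follows from (N4). If $c$
is arbitrary and $\mu=\nabla F_L(c)$, then $c$ maximizes the left-hand side by
concavity. Equality then holds throughout, so $\MA(\chi_c)=\mu$ by (N1).
Together with (V1), this proves (i).

In (iii), we may assume $c\le c'$ and $c_v=c'_v$. Let $e_v$ be the basis vector
at $v$, and let $t>0$. The norms attached to $c-te_v$ and $c'-te_v$ are the
minima of $\chi_c$ and $\chi_{c'}$ with one and the same norm. By (N3),
\[
F_L(c)-F_L(c-te_v)\le F_L(c')-F_L(c'-te_v).
\]
Dividing by $t$ and letting $t\to0$ gives (iii).

The first assertion in (iv) follows from~\eqref{equ:model} and (V2), by
translation invariance and continuity. So does (v), since a concave homogeneous
function is superadditive and a nef class is a limit of ample ones. Finally,
$m_L(\f_\mu|_\Sigma)=\mu$ by (N2). This gives the second assertion in (iv) when
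$\mu$ has full support, and the general case follows by continuity of
$\mu\mapsto\f_\mu|_\Sigma$.
\end{proof}

The next lemma lets us reduce our estimates to the smooth case.

\begin{lem}\label{lem:resol}
Let $H$ be an ample line bundle on $X'$, and set $L_\e:=\pi^*L+\e H$ for
$\e\in\Q_{>0}$. Then $\|\mu\|_{L_\e}\to\|\mu\|_L$ and
$\ess_{L_\e}(\mu)\to\ess_L(\mu)$ as $\e\to0$, for all $\mu\in\Mdiv$.
\end{lem}

\begin{proof}
The same model $Y$ serves for $X$ and $X'$. By~\eqref{equ:model} and continuity
of the volume, $F_{L_\e}\to F_L$ locally uniformly. The maxima in
Lemma~\ref{lem:mass}~(ii) are achieved in a fixed compact set, so the energies
converge. Applying this to Dirac masses gives the second point.
\end{proof}

\subsection{A stability estimate}
Set $\gamma:=(6/7)^{1/n}<1$.

\begin{prop}\label{prop:stab}
Assume that $X$ is smooth. Let $\mu,\mu',\rho$ be probability measures on
$\Sigma$, and let $\f\in\CPSH(L)$ satisfy $\f(v_\triv)=0$ and
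$\f|_\Sigma\in U_L$. Suppose that
\[
m_L(\f|_\Sigma)\ge(1-\eta)\mu,\qquad\mu'\le\mu+\e\rho,
\]
where $\eta,\e\ge0$ are such that
\[
t:=\frac{2(\eta+8\e^{1/n})}{1-\gamma}\in(0,1].
\]
Then, for any $\Gamma\subset\Sigma$ with $\mu(\Gamma)\ge1/4$, there exists
$\nu\in\Mdiv$ with $\tee(\nu)\le2\tee(\mu)+\tee(\rho)$ such that
\begin{equation}\label{equ:stab}
\f-\f_{\mu'}\le\max_\Gamma\left(\f-\f_{\mu'}+t\tee\right)-t\f_\nu
\quad\text{on }\Xan.
\end{equation}
\end{prop}

\begin{proof}
The measure $\frac76\mu|_{\Sigma\smallsetminus\Gamma}+\frac18\rho$ has mass at
most $1$. Add a multiple of $\delta_{v_\triv}$ to obtain a probability measure
$\nu$, and set
\[
\psi:=(1-t)\f+t\f_\nu\in\CPSH(L).
\]
By~\eqref{equ:dom}, $\psi-\f_{\mu'}$ achieves its supremum over $\Xan$ at some
$v\in\supp\mu'$. Lemma~\ref{lem:mass}~(iii) gives
$m_L(\psi|_\Sigma)_v\le\mu'_v$.

We claim that $v\in\Gamma$. Otherwise, $\nu_v\ge\frac76\mu_v+\frac18\rho_v$,
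which is positive because $\mu'_v>0$. In particular,
$\mu_v^{1/n}\le\gamma\nu_v^{1/n}$ and $\rho_v^{1/n}\le8\nu_v^{1/n}$. By
Lemma~\ref{lem:mass}~(iv),
\begin{align*}
m_L(\psi|_\Sigma)_v^{1/n}
&\ge(1-t)(1-\eta)\mu_v^{1/n}+t\nu_v^{1/n}\\
&\ge\mu_v^{1/n}+\bigl(t(1-\gamma)-\eta\bigr)\nu_v^{1/n}\\
&>\mu_v^{1/n}+8\e^{1/n}\nu_v^{1/n}
\ge\mu_v^{1/n}+(\e\rho_v)^{1/n}\ge(\mu'_v)^{1/n},
\end{align*}
a contradiction.

For any $w\in\Xan$, we now have
\begin{align*}
(\f-\f_{\mu'})(w)&=(\psi-\f_{\mu'})(w)+t(\f-\f_\nu)(w)\\
&\le(\f-\f_{\mu'})(v)+t(\f_\nu-\f)(v)-t\f_\nu(w).
\end{align*}
Since $v\in\Gamma$ and $(\f_\nu-\f)(v)\le\tee(v)$, this proves~\eqref{equ:stab}.
\end{proof}

The set $\Gamma$ will always be chosen as follows. Given
$f\colon\Sigma\to\R$, let $a$ be a median of $f$ with respect to $\mu$, and set
\begin{equation}\label{equ:Gamma}
\Gamma_-:=\{f\le a,\ \tee\le8\tee(\mu)\},\qquad
\Gamma_+:=\{f\ge a,\ \tee\le8\tee(\mu)\}.
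\end{equation}
By Markov's inequality, $\mu(\Gamma_\pm)\ge3/8$.

\subsection{Varying the polarization}

\begin{prop}\label{prop:taylor}
There exists $s_n\in(0,1]$, depending only on $n$, with the following property.
Let $\theta$ be a $\Q$-line bundle such that $\theta$ and $L-\theta$ are nef.
Then
\[
\bigl|\,\|\mu\|_{L+s\theta}-\|\mu\|_L-s\nabla_\theta\|\mu\|_L\bigr|
\lesssim s^2\ess(\mu)
\]
for all $\mu\in\Mdiv$ and all rational $s\in(0,s_n]$.
\end{prop}

\begin{proof}
Set $s_n:=(1-\gamma)/2n$, $L_s:=L+s\theta$ and $g(s):=\|\mu\|_{L_s}$. A
subscript $s$ refers to the polarization $L_s$. Note that
$V\le V_s\le(1+s)^nV$ and $\tee_s\le2\tee$.

Assume first that $X$ is smooth, and pick $\Sigma\supset\supp\mu$. Let $\f$ and
$\f_s$ be the potentials of $\mu$ for $L$ and $L_s$. Set
\[
p(s):=\en_s(\f)-\int\f\,d\mu
=\frac{(L+s\theta,\f)^{n+1}}{(n+1)V_s}-\int\f\,d\mu.
\]
Then $p(0)=g(0)$, and $p(s)\le g(s)$ because $\f$ is $L_s$-psh.

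\smallskip\noindent
\emph{Step 1: $|p''|\lesssim\tee(\mu)$ on $[0,1]$.}
For $0\le j\le n+1$ we have
\[
0\ge(\theta,0)^j(L,\f)^{n+1-j}\ge(L,0)^j(L,\f)^{n+1-j}
\ge2^{n+1}(L,\f/2)^{n+1}.
\]
Indeed, the second inequality uses that $L-\theta$ is nef, and the third
follows by expanding $\bigl((L,0)+(L,\f)\bigr)^{n+1}$ into nonpositive terms.
Now $\en(\f/2)\ge\en(\f)/2\ge-\tee(\mu)/2$ by~\eqref{equ:Ebound}. The
coefficients of the polynomial $(L+s\theta,\f)^{n+1}$ are therefore
$\lesssim V\tee(\mu)$ in absolute value. Those of $V_s$ are $\lesssim V$, and
$V_s\ge V$, so the claim follows.

\smallskip\noindent
\emph{Step 2: comparison of the potentials.}
Set $f:=\f_s-\f$, and define $a$ and $\Gamma_\pm$ by~\eqref{equ:Gamma}. We
apply Proposition~\ref{prop:stab} twice, with $\mu'=\mu$,
$\rho=\delta_{v_\triv}$, $\e=0$ and $\eta=ns$. Thus $t=s/s_n$.

First use the polarization $L_s$, the function $\f$ and the set $\Gamma_+$. The
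hypotheses hold by Lemma~\ref{lem:mass}~(iv) and~(v), since $V/V_s\ge1-ns$.
This gives
\begin{equation}\label{equ:lower}
a-f\lesssim s\,(\tee(\mu)+\tee)\quad\text{on }\Sigma.
\end{equation}
Next use the polarization $L$, the function $\tilde\f:=\f_s/(1+s)$ and the set
$\Gamma_-$. The function $\tilde\f$ is the potential of $\mu$ for $L_s/(1+s)$,
and $L-L_s/(1+s)$ is nef, so the hypotheses hold for the same reason. Since
$\f_s\le\tilde\f\le\f_s+2s\tee$, we obtain $\nu\in\Mdiv$ with
$\tee(\nu)\le2\tee(\mu)$ and
\begin{equation}\label{equ:upper}
f-a\lesssim s\,(\tee(\mu)-\f_\nu)\quad\text{on }\Xan,
\end{equation}
where $\f_\nu$ is the potential of $\nu$ for $L$.

\smallskip\noindent
\emph{Step 3: $g(s)-p(s)\lesssim s^2\tee(\mu)$.}
Expanding $(L+s\theta+dd^c\f)^n$ gives $\MA_s(\f)=(1-r)\mu+\sigma$. Here
$r=1-V/V_s\le ns$, and $\sigma$ is a nonnegative measure of mass $r$. As in
Step~1, we have
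\[
\theta^j\wedge(L+dd^c\f)^{n-j}\le2^n\bigl(L+dd^c(\f/2)\bigr)^n,
\]
and hence $\sigma\lesssim s\MA(\f/2)$. Applying~\eqref{equ:conc} for $L_s$, and
then~\eqref{equ:lower} and~\eqref{equ:upper}, we get
\begin{align*}
g(s)-p(s)&\le\int f\,(\MA_s(\f)-\mu)
=\int(f-a)\,d\sigma+r\int(a-f)\,d\mu\\
&\lesssim s^2\left(\tee(\mu)+\int(-\f_\nu)\MA(\f/2)\right).
\end{align*}
The energy $\en(\f/2)$ is an average of $n+1$ nonpositive terms, one of which
is $\int(\f/2)\MA(\f/2)$. Using~\eqref{equ:conc} and~\eqref{equ:Ebound} again,
we infer
\[
\int(-\f_\nu)\MA(\f/2)\le-\en(\f_\nu)-(n+1)\en(\f/2)\lesssim\tee(\mu).
\]
This proves the claim. It follows that $g'(0)=p'(0)$, and Step~1 yields the
result in the smooth case.

\smallskip
In general, apply the smooth case to $(X',L_\e)$ and $\pi^*\theta$. For
rational $0<s'\le s\le s_n$, it shows that the difference quotients of
$u\mapsto\|\mu\|_{L_\e+u\pi^*\theta}$ on $[0,s]$ and on $[0,s']$ differ by
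$\lesssim s\ess_{L_\e}(\mu)$. We conclude by letting $\e\to0$, using
Lemma~\ref{lem:resol}, and then $s'\to0$.
\end{proof}

\section{Sampling divisorial measures}\label{sec:sampling}
Fix $\mu\in\Mdiv$, and $\Sigma\supset\supp\mu$ as in~\S\ref{sec:mass}. All
random variables below take finitely many values.

\subsection{Proof of Theorem B}
The first inequality holds by convexity of the energy. For the second one, we
may assume that $X$ is smooth, by Lemma~\ref{lem:resol}.

Let $v_1,\dots,v_N,v'_1$ be independent with law $\mu$. Denote by $\mu'_N$ the
measure obtained from $\mu_N$ by replacing $v_1$ with $v'_1$. Let $\f$ and
$\f'$ be the potentials of $\mu_N$ and $\mu'_N$, and set
\[
f:=\f-\f',\qquad D:=f(v'_1)-f(v_1).
\]
We have $\|\mu_N\|=\en(\f)-\int\f\,d\mu_N$ and
$\|\mu\|\ge\en(\f)-\int\f\,d\mu$. Moreover, $\f$ is independent of $v'_1$ and
symmetric in $v_1,\dots,v_N$, while exchanging $v_1$ and $v'_1$ exchanges $\f$
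and $\f'$. Hence
\begin{equation}\label{equ:bias}
\EE\|\mu_N\|-\|\mu\|\le\EE\int\f\,(\mu-\mu_N)
=\EE\left[\f(v'_1)-\f(v_1)\right]=\tfrac12\EE D.
\end{equation}
We claim that, for every outcome,
\begin{equation}\label{equ:D}
D\le t\left(16\tee(\mu_N)+\tee(v_1)+\tee(v'_1)\right),\qquad
t:=\frac{16}{1-\gamma}N^{-1/n}.
\end{equation}
If $t>1$, this follows from (N4), which gives $D\le\tee(v_1)+\tee(v'_1)$.

Assume $t\le1$, so that $N\ge16$. Define $a$ and $\Gamma_\pm$
by~\eqref{equ:Gamma}, using the measure $\mu_N$. Since
$\mu'_N\le\mu_N+\frac1N\delta_{v'_1}$, Proposition~\ref{prop:stab} applies with
$\eta=0$, $\e=1/N$ and the set $\Gamma_-$. Together with (N4), it yields
\[
f(v'_1)\le a+8t\tee(\mu_N)+t\tee(v'_1).
\]
We also have $\mu_N\le\mu'_N+\frac1N\delta_{v_1}$ and
$\mu'_N(\Gamma_+)\ge\frac38-\frac1N\ge\frac14$. Exchanging the two measures
thus gives
\[
-f(v_1)\le-a+8t\tee(\mu_N)+t\tee(v_1).
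\]
The sum of these inequalities is~\eqref{equ:D}. Taking expectations, we get
$\EE D\le18t\tee(\mu)\lesssim N^{-1/n}\ess(\mu)$, and we conclude
by~\eqref{equ:bias}. The optimality of the exponent is shown by the following
example. \qed

\begin{exam}
Take $(X,L)=(\P^n,\cO(1))$ and
$\mu=(1-p)\delta_{v_\triv}+p\,\delta_{\ord_x}$, with $x$ a closed point. The
norm defined by $\ord_x$ has spectral measure $n\la^{n-1}d\la$ on $[0,1]$.
Hence
\[
\|\mu\|=\max_{0\le c\le1}\left\{pc-\frac{c^{n+1}}{n+1}\right\}
=\frac{n}{n+1}\,p^{1+1/n}=p^{1/n}\ess(\mu).
\]
The measure $\mu_N$ is of the same form, with $p$ replaced by a multiple of
$1/N$. Therefore $\|\mu_N\|\ge N^{-1/n}\ess(\mu_N)$, and
\[
\EE\|\mu_N\|-\|\mu\|\ge\left(N^{-1/n}-p^{1/n}\right)\ess(\mu).
\]
Here $p>0$ can be taken arbitrarily small.
\end{exam}

\subsection{Proof of Theorem A}
The inequality $\tau\le\tau_N$ is clear. Pick a rational number $t>\kappa$.
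Since $L$ is ample, there is a rational $\la\ge0$ such that $K+\la L$ and
$tL-(K+\la L)$ are nef. Set $\theta:=L-t^{-1}(K+\la L)$. Then $\theta$ and
$L-\theta$ are nef, and $K=(t-\la)L-t\theta$. Consider
\[
h(s):=\EE\|\mu_N\|_{L+s\theta}-\|\mu\|_{L+s\theta},\qquad s\ge0.
\]
The entropy is linear and $\nabla_L\|\cdot\|=\|\cdot\|$, so
\[
\EE\beta(\mu_N)-\beta(\mu)=(t-\la)h(0)-th'(0).
\]
By Theorem~B, we have $h\ge0$ and $h(0)\lesssim N^{-1/n}\ess(\mu)$. Apply
Proposition~\ref{prop:taylor} to $\mu$ and to each value of $\mu_N$. Since
$\EE\ess(\mu_N)=\ess(\mu)$, we get
\[
0\le h(s)\le h(0)+sh'(0)+Cs^2\ess(\mu)
\]
for rational $s\in(0,s_n]$, with $C$ depending only on $n$. Choosing $s$
between $\frac12s_nN^{-1/2n}$ and $s_nN^{-1/2n}$ gives
$-h'(0)\lesssim N^{-1/2n}\ess(\mu)$. Since $\la h(0)\ge0$, letting $t\to\kappa$
yields
\[
\EE\beta(\mu_N)\le\beta(\mu)+C_n\kappa N^{-1/2n}\ess(\mu).
\]
We may assume $\tau_N>-\infty$. Then $\beta(\mu_N)\ge\tau_N\ess(\mu_N)$ for
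every outcome, both sides being zero when all the $v_i$ are trivial. Thus
\[
\tau_N\ess(\mu)\le\beta(\mu)+C_n\kappa N^{-1/2n}\ess(\mu).
\]
This holds for every $\mu\in\Mdiv$, and the result follows. \qed

\section{Canonical approximants}\label{sec:approx}
We first prove a quantitative Fujita approximation theorem, and then apply it
to the line bundles $\cL_c$ of~\S\ref{sec:mass}. In this section, implicit
constants are independent of $d$ but may depend on all other data.

\subsection{The rate of Fujita approximation}
Let $\cL$ be a big line bundle on a smooth projective variety $Y$ of dimension
$n+1$. For $d$ sufficiently divisible, let $\fa_d$ be the base ideal of
$|d\cL|$, and let $Y_d\to Y$ be a log resolution of $\fa_d$. Write
$\fa_d\cdot\cO_{Y_d}=\cO_{Y_d}(-dD_d)$ and $P_d:=\cL-D_d$, so that $dP_d$ is
base point free. We omit pullbacks from the notation, and compute intersection
numbers on a common model. By Fujita's theorem,
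$(P_d^{n+1})\to\vol(\cL)$, see~\cite[\S11.4]{Laz04}.

\begin{thm}\label{thm:fujita}
For $d$ sufficiently divisible, we have
\[
\vol(\cL)-(P_d^{n+1})=O(d^{-2}),\qquad
\sum_EA_Y(E)\,(P_d^n\cdot E)=O(d^{-1}),
\]
where $E$ runs over the components of $D_d$.
\end{thm}

We use the asymptotic multiplier ideals $\cJ_m:=\cJ(\|m\cL\|)$,
see~\cite[\S\S11.1--11.2]{Laz04}. They satisfy
\begin{equation}\label{equ:mult}
\cJ(\fa_d^{m/d})\subset\cJ_m,\qquad
\fa_e^m\subset\cJ_{me}\subset\cJ_m^e,
\end{equation}
and there is a very ample line bundle $H$ such that $\cO_Y(H+m\cL)\otimes\cJ_m$
is globally generated for all $m\ge1$. After replacing $H$ with a multiple, we
can find $d_0$ such that the base ideal $\fg$ of $|d_0\cL-H|$ has zero locus
$\Bp(\cL)$. Then $P_{d_0}$ is big, and
\begin{equation}\label{equ:g}
\fg\cdot\cJ_{d-d_0}\subset\fa_d\quad\text{for }d>d_0.
\end{equation}
From now on, $d>d_0$ is a multiple of $d_0$.

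\begin{lem}\label{lem:logdisc}
If $E$ is a component of $D_d$ with $(P_d^n\cdot E)>0$, then
$A_Y(E)\le(n+1)\ord_E(\fg)$.
\end{lem}

\begin{proof}
Work on a neighborhood of the generic point of the image of $E$ in $Y$, with
\'etale coordinates $x_0,\dots,x_n$ and a trivialization of $\cL$.

Let $f$ be a nonzero local section of $\fa_d$. The form
$\frac{df}{f}\wedge\bigwedge_{i\ne j}dx_i$ has at most a simple pole along any
prime divisor $E'$ over this neighborhood. Hence
\[
\ord_{E'}(\partial_jf)+A_Y(E')\ge\ord_{E'}(f)\ge\ord_{E'}(\fa_d).
\]
The left-hand side is positive, so it is strictly larger than
$(1-d_0/d)\ord_{E'}(\fa_d)$. Thus
$\partial_jf\in\cJ(\fa_d^{1-d_0/d})\subset\cJ_{d-d_0}$. Setting
$a:=\ord_E(\fa_d)>0$, we deduce from~\eqref{equ:g} that
\begin{equation}\label{equ:deriv}
\ord_E(\partial_jf)\ge a-\ord_E(\fg).
\end{equation}

By assumption, the morphism defined by $|dP_d|$ is generically finite on $E$.
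We can therefore choose sections $f_0,\dots,f_n$ of $d\cL$, each of order $a$
along $E$, such that the ratios $h_i:=f_i/f_0$ with $i\ge1$ restrict to a
transcendence basis of $k(E)$. Since $a>0$ and $k$ has characteristic $0$, the
form
\[
df_0\wedge\dots\wedge df_n=f_0^n\,df_0\wedge dh_1\wedge\dots\wedge dh_n
\]
vanishes along $E$ to order exactly $(n+1)a-1$. This means that
\[
(n+1)a=A_Y(E)+\ord_E\det(\partial_jf_i),
\]
and we conclude by~\eqref{equ:deriv}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fujita}]
Let $G$ be the effective divisor defined by $\fg$ on a fixed log resolution,
and set
\[
\e_d:=\vol(\cL)-(P_d^{n+1})\ge0,\qquad q_d:=(P_d^n\cdot G)\ge0.
\]
We bound each of these quantities in terms of the other.

The pushforward $G_Y$ of $G$ to $Y$ is supported in $\Bp(\cL)$. By (V1) and
(V2), the concave function $t\mapsto\vol(\cL+tG_Y)^{1/(n+1)}$ has zero
derivative at $t=0$. For $t\ge0$, we thus have
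\[
\vol(P_d+tG)\le\vol(\cL+tG_Y)\le\vol(\cL).
\]
We can apply (V3) with $\omega$ independent of $d$, because $\cL-P_d$ is
effective. This gives $(n+1)tq_d\le\e_d+Ct^2$ for all $t\in[0,1]$. As $\e_d$ is
bounded, it follows that
\begin{equation}\label{equ:orth}
q_d=O(\e_d^{1/2}).
\end{equation}

Now let $e$ be sufficiently divisible. By~\eqref{equ:mult} and~\eqref{equ:g},
every divisorial valuation $w$ satisfies
$w(\fa_d)\le w(\fg)+\frac dew(\fa_e)$. In other words, $P_d+d^{-1}G-P_e$ is
effective. The Khovanskii--Teissier inequality yields
\[
(P_e^{n+1})^{\frac1{n+1}}(P_d^{n+1})^{\frac n{n+1}}
\le(P_e\cdot P_d^n)\le(P_d^{n+1})+d^{-1}q_d.
\]
Let $e\to\infty$. Since $(P_d^{n+1})\ge(P_{d_0}^{n+1})>0$ and $q_d$ is bounded,
we obtain $\e_d=O(q_d/d)$. Combined with~\eqref{equ:orth}, this gives
$\e_d=O(d^{-2})$ and $q_d=O(d^{-1})$.

Finally, $P_d$ is nef, so Lemma~\ref{lem:logdisc} shows that
$\sum_EA_Y(E)(P_d^n\cdot E)\le(n+1)q_d$.
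\end{proof}

\subsection{Proof of Theorem C}
The statement is unaffected by scaling and translating $\chi$. We may thus
assume that $\chi$ is defined by $\Z$-valued valuations and positive rational
constants. Then $\chi$ is $\Z$-valued on $R_d$ for $d$ sufficiently divisible.
Choose $Y$ and $\Sigma$ as in~\S\ref{sec:mass}, with $\Sigma$ containing these
valuations. Assigning large constants to the other elements of $\Sigma$, we get
$\chi=\chi_c$ with $c\in\Q^\Sigma_{>0}$.

Apply Theorem~\ref{thm:fujita} to a multiple of $\cL_c$.
By~\eqref{equ:sections}, the base ideal $\fa_d$ of $|d\cL_c|$ is invariant and
cosupported in $Y_0$. We may therefore choose $Y_d$ to be again a model as
in~\S\ref{sec:mass}, with set of valuations $\Sigma_d$. On $Y_d$, write
$P_d=\cL_{c'}$ and $\cL_c=\cL_{c''}$ with $c',c''\in\Q^{\Sigma_d}$. Then
$c'\le c''$, with equality at $v$ iff $E_v$ is not a component of $D_d$.

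By~\eqref{equ:sections} again, the semiample test configuration $(Y_d,P_d)$
represents the function $\FS(\chi_d)$. The intersection formulas for the energy
and the Monge--Amp\`ere measure, see~\cite[\S4.2, Theorem~5.1]{BoJ25a}, give
\[
\vol(\chi_d)=\frac{(P_d^{n+1})}{(n+1)V},\qquad
\MA(\chi_d)=V^{-1}\sum_{v\in\Sigma_d}b_v(P_d^n\cdot E_v)\,\delta_v=m_L(c').
\]
Since $\chi_d\le\chi$, the estimate $\dd_1(\chi_d,\chi)=O(d^{-2})$ follows from
(N3), \eqref{equ:model} and Theorem~\ref{thm:fujita}.

Write $\MA(\chi_d)=\nu_d+\nu'_d$, where $\nu'_d$ collects the components of
$D_d$. As $\MA(\chi)=m_L(c'')$, Lemma~\ref{lem:mass}~(iii) gives
$\nu_d\le\MA(\chi)$.

To estimate $\nu'_d$, recall from~\cite[Proposition~4.11]{BHJ17} that
\[
b_vA_{X,B}(v)=A_{X\times\P^1,B\times\P^1}(E_v)-b_v.
\]
The right-hand side equals $A_Y(E_v)+\ord_{E_v}(\Delta)$ for a fixed
$\Q$-divisor $\Delta$ on $Y$, and $b_v=\ord_{E_v}(Y_0)$. Every effective
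divisor on the smooth variety $Y$ has positive log canonical threshold. Hence
$b_v(1+|A_{X,B}(v)|)\le CA_Y(E_v)$, with $C$ independent of $d$ and $v$. By
Theorem~\ref{thm:fujita},
\[
\int(1+|A_{X,B}|)\,d\nu'_d=O(d^{-1}).
\]
The nonnegative measure $\MA(\chi)-\nu_d$ has the same mass as $\nu'_d$, and is
supported in the fixed finite set $\Sigma$. It therefore satisfies the same
estimate, and we are done. \qed

\subsection{Proof of Corollary D}
We begin with two observations. First, if $\chi$ is a rational divisorial norm,
then $\MA(\chi_d)\to\MA(\chi)$ strongly~\cite[Proposition~7.4]{BoJ25a}.
Together with Theorem~C, this gives
\begin{equation}\label{equ:limit}
\beta(\MA(\chi_d))\to\beta(\MA(\chi)),\qquad
\|\MA(\chi_d)\|\to\|\MA(\chi)\|.
\end{equation}
Second, for any finite $\Sigma\subset\Xdiv$, the measure $\MA(\chi_c)$ is
supported in $\Sigma$ and is strongly continuous in $c\in\R^\Sigma$. Its energy
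and its $\beta$-invariant are thus continuous in $c$.

By (N2), an inequality $\beta\ge\e\|\cdot\|$ for test configurations therefore
extends to all of $\Mdiv$. Hence uniform K-stability is equivalent to
divisorial stability.

If $\tau>0$, then the pair is divisorially stable, because
$\|\mu\|\le\ess(\mu)$. Conversely, assume that the pair is subklt and that
$\beta\ge\e\|\cdot\|$ with $\e>0$. Then $A_{X,B}\ge\delta\ess$ on $\Xdiv$ for
some $\delta>0$, see~\cite{BlJ20} and~\cite[\S3]{BoJ23}. It follows that
\[
\delta\ess(\mu)\le\Ent(\mu)\le\beta(\mu)+C\|\mu\|\le(1+C/\e)\beta(\mu),
\]
so $\tau>0$. By Theorem~A, we have $\tau>0$ iff
$\tau_N>C_n\kappa N^{-1/2n}$ for some $N$. This proves (i).

For polarized complex manifolds, divisorial stability implies the existence of
a unique cscK metric~\cite{CC21,Li22,BoJ23}. The latter in turn implies uniform
K-stability~\cite{BDL20,BHJ19}, and (ii) follows.

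In the situation of (iii), Theorem~A gives $\tau_N<0$. We thus have
$\beta(\mu)<0$ for some $\mu$ supported in a set $\Sigma$ of at most $N$
valuations. By (N2) and the second observation, $\beta(\MA(\chi_c))<0$ for some
$c\in\Q^\Sigma$. After scaling, the norm $\chi:=\chi_c$ is $\Z$-valued, so each
$\chi_d$ is an ample test configuration. By~\eqref{equ:limit}, its Mabuchi
energy is negative for $d$ sufficiently divisible. \qed

\end{document}
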